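\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newtheorem{defn}[thm]{Definition}

\def\ZZ{{\mathbb Z}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\DD{{\mathbb D}}
\def\O{{\mathcal O}}
\def\T{{\mathcal T}}
\def\Sec{{\mathcal S}}
\def\XX{{\mathfrak X}}
\def\Pic{\operatorname{Pic}}
\def\Sym{\operatorname{Sym}}
\def\Ext{\operatorname{Ext}}
\def\leq{\leqslant}
\def\geq{\geqslant}

\begin{document}

\title{Entire curves on simply connected surfaces of geometric genus zero}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct simply connected Kobayashi hyperbolic surfaces with $p_g=0$ and $K^2=2$. It follows that a hyperbolic surface can be homeomorphic to a del Pezzo surface, and that a hyperbolic projective manifold can be diffeomorphic to a Fano manifold.
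\end{abstract}

\maketitle

\section{Introduction}

By Brody's theorem \cite{Br}, a compact complex manifold is (Kobayashi) hyperbolic if and only if it contains no {\it entire curve}\footnote{An entire curve is a nonconstant holomorphic map with source $\CC$.}. The classical examples are hyperbolic because their universal covers are, and simply connected ones are much harder to find. The first were the surfaces of large degree in $\PP^3$ of Brody and Green \cite{BG}. Later efforts to lower the invariants led to Duval's sextic \cite{Du}, with $K^2=24$ and $p_g=10$, and to Liu's double plane \cite{Liu}, with $K^2=8$ and $p_g=6$. To our knowledge these last values are the smallest in the literature for a simply connected hyperbolic surface; see \cite{ANY} for a recent discussion of surfaces with small invariants.

There are hyperbolic surfaces with $p_g=0$, such as fake projective planes and free quotients of products of curves, but the known ones have infinite fundamental group. There are also simply connected surfaces of general type with $p_g=0$ \cite{Ba,LP}. Whether such a surface can be hyperbolic has, as far as we know, remained open. McQuillan's theorem on the degeneracy of entire curves \cite{McQ} requires $c_1^2>c_2$, which here means $K^2\geq 7$. Moreover, degeneracy results (see \cite{Ent} for recent work) do not exclude rational and elliptic curves.

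Our first main result settles this problem:

\begin{thm}\label{main1}
There exist simply connected smooth complex projective surfaces with ample canonical class, $p_g=0$ and $K^2=2$ that are Kobayashi hyperbolic.
\end{thm}

The surfaces are smoothings of a union of two elliptic ruled surfaces glued along a curve $D$ of genus two, and are constructed in \S\ref{sec:flat}. The total space of the smoothing has six nodes on $D$, and a limit of entire curves can meet $D$ only at these points. In \S\ref{sec:ruled} we show that such a limit lies in one of sixteen fibers of the rulings. Indeed, any other limit would produce an elliptic curve meeting $D$ only at the six points, and we exclude this by a congruence modulo $3$. The sixteen fibers do carry entire curves with the required property, so a further argument is needed near them. It is given in \S\ref{sec:hyp}.

Several ingredients have precedents. Controlling limits of entire curves along a double curve by Hurwitz's theorem is the deformation method of Zaidenberg \cite{Za}, also used in \cite{Du,Liu}. Galati and Knutsen \cite{GK} use an elliptic ruled component of a degeneration to confine limits of rational curves to its fibers, and so obtain a divisibility condition. Elliptic ruled surfaces with a trisection of genus two occur as normalizations of stable Godeaux surfaces in \cite{FPR}, and these are smoothed in \cite{FFP}. Proposition \ref{prop:finite} is in the spirit of Nevanlinna's unicity theorems, and Proposition \ref{prop:dich} in that of the normality theorems of Bloch and Cartan.

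A hyperbolic projective surface has $K^2\geq 1$, and our argument leaves this last value undecided:

\begin{question}
Is there a hyperbolic projective surface with $K^2=1$?
\end{question}

The second main result is deduced from the first at the end of \S\ref{sec:hyp}. It shows that the underlying manifold does not distinguish hyperbolic varieties from rational ones.

\begin{thm}\label{main2}
Let $S$ be a surface as in Theorem \ref{main1} and $Y$ a del Pezzo surface of degree $2$. Then $S$ is homeomorphic to $Y$. For every $k\geq 2$, the hyperbolic manifold $S^k$ is diffeomorphic to the rational Fano manifold $Y^k$.
\end{thm}

\section{Preliminary results}\label{sec:flat}

\subsection{Curves of genus two with two triple covers}

Let $\pi:D\to E$ be a nonconstant map from a curve of genus two to an elliptic curve. Two lines in $H^0(K_D)$ are attached to it: the pullback of $H^0(K_E)$, and the kernel of the trace map.

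\begin{lemma}\label{lemma:curve}
There are a smooth curve $D$ of genus two and morphisms $\pi_i:D\to E_i$ of degree $3$ onto elliptic curves, $i=1,2$, such that:
\begin{itemize}
\item[(i)] $(\pi_1,\pi_2):D\to E_1\times E_2$ is an embedding and induces an isomorphism on $H_1(-,\ZZ)$;
\item[(ii)] each $\pi_i$ has two simple ramification points, and the ramified fibers of $\pi_1$ are disjoint from those of $\pi_2$;
\item[(iii)] if $\xi_i$ spans $\pi_i^*H^0(K_{E_i})$ and $\eta_i$ spans the kernel of the trace of $\pi_i$, then $\xi_1\eta_1$ and $\xi_2\eta_2$ are linearly independent in $H^0(2K_D)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\alpha:E_1\to E_2$ be an isogeny with cyclic kernel of order $8$. On $A=E_1\times E_2$, let $\Gamma$ be its graph and $\Phi_i$ the fiber over $0$ of the projection to $E_i$. Then $\Phi_1\cdot\Phi_2=\Gamma\cdot\Phi_1=1$ and $\Gamma\cdot\Phi_2=8$. Hence
\[
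\Theta:=\Gamma-5\Phi_1+2\Phi_2
\quad\mbox{satisfies}\quad
\Theta^2=2,\qquad \Theta\cdot\Phi_1=\Theta\cdot\Phi_2=3.
\]
Thus $\Theta$ is a principal polarization. Let $D$ be the unique member of $|\Theta|$ and $\pi_1,\pi_2$ its projections. By a theorem of Weil (cf. \cite[Cor. 11.8.2]{BL}), either $D$ is smooth of genus two with Jacobian $A$, or $D$ consists of two elliptic curves meeting transversally at one point. The second case occurs precisely when $A$ contains an elliptic curve of $\Theta$-degree $1$.

Assume that $E_1$ has no complex multiplication. Every elliptic subgroup of $A$ is then the image of a map $z\mapsto(xz,y\alpha(z))$ with $x,y$ coprime integers. This map has a kernel of order $\gcd(x,8)$, so the subgroup has $\Theta$-degree
\[
\frac{8(x-y)^2-5x^2+16y^2}{\gcd(x,8)}=\frac{3x^2-16xy+24y^2}{\gcd(x,8)}.
\]
This is congruent to $3$ modulo $8$ if $\gcd(x,8)\in\{1,8\}$, and is even otherwise. Hence $D$ is smooth and (i) holds.

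In particular $\xi_1,\xi_2$ are independent. As $H^0(2K_D)=\Sym^2H^0(K_D)$, condition (iii) can fail only if $\xi_2$ is proportional to $\eta_1$. That would give $\int_D\xi_2\wedge\overline{\xi}_1=0$. But the form $dz_2\wedge d\overline z_1$ on $A$ vanishes on $\Phi_1$ and $\Phi_2$ and has nonzero integral over $\Gamma$. Thus (iii) holds too.

To obtain (ii), start from the special case
\[
E_1=E_2=\CC/\ZZ\big[\tfrac{1+\sqrt{-7}}{2}\big],\qquad \alpha=\tfrac{5+\sqrt{-7}}{2}.
\]
Here $\alpha$ has norm $8$ and is not divisible by $2$, so its kernel is cyclic. Since $\alpha-1$ has norm $4$, the diagonal has $\Theta$-degree $4-5+2=1$. Therefore $D$ is the union of a translate of the diagonal and an elliptic curve that is \'etale of degree $2$ over each factor. Let $o$ be the node. Both $\pi_i$ are \'etale away from $o$, and the fiber of $\pi_i$ through $o$ contains exactly one more point $b_i$. We have $b_1\neq b_2$, because $(\pi_1,\pi_2)$ is injective.

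Now deform $(E_1,\ker\alpha)$ slightly, so that $E_1$ has no complex multiplication. The curve $D$ varies in a flat family, since $h^0(\Theta)=1$ throughout. The ramification points of $\pi_i$ stay close to $o$, and each ramified fiber also contains a point close to $b_i$. Hence the ramification is simple. As $\pi_1$ and $\pi_2$ have no common ramification point by (i), condition (ii) follows.
\end{proof}

We fix $D,\pi_1,\pi_2$ as in the lemma for the rest of the paper.

\subsection{Smoothings of a union of two elliptic ruled surfaces}

Let $\pi:D\to E$ be either of the two covers. Write $\pi_*\O_D=\O_E\oplus V^\vee$, so that $V$ has rank $2$ and degree $1$.

The bundle $V$ is stable. Otherwise $V^\vee$ contains a line bundle $N$ of degree $\geq0$, and the induced nonzero map $\pi^*N\to\O_D$ forces $\pi^*N$ to be trivial. By Lemma \ref{lemma:curve}(i), $\pi^*$ is injective on $\Pic^0(E)$. So $N$ is trivial, contradicting $h^0(V^\vee)=0$.

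Let $R=\PP(V)$ be the ruled surface of rank one quotients of $V$, with tautological class $M$ and fiber class $F$. We denote its projection to $E$ by $\pi$ as well. Since $V$ is stable of positive degree, $M$ is ample \cite{Ha}. By the structure theorem for triple covers \cite{Mi,CE}, the curve $D$ embeds in $R$ over $E$ as a member of $|3M-\pi^*\det V|$. As $K_R\sim-2M+\pi^*\det V$, we get
\begin{equation}\label{eq:num}
K_R+D\sim M,\qquad M^2=1,\qquad M\cdot D=2,\qquad F\cdot D=3,\qquad D^2=3.
\end{equation}
The space $H^0(R,M)=H^0(E,V)$ has dimension one, and restricts to the line of forms of trace zero in $H^0(K_D)$.

Let $R_1,R_2$ be the two surfaces obtained in this way, and glue them along $D$ to form the normal crossing surface
\[
X:=R_1\cup_D R_2 .
\]
Its dualizing sheaf restricts to $M$ on each component, so it is ample, and $K_X^2=2$. Moreover $\chi(\O_X)=0+0-\chi(\O_D)=1$. The sheaf $\T^1:=\mathcal{E}xt^1(\Omega_X,\O_X)$ is the line bundle $N_{D/R_1}\otimes N_{D/R_2}$ on $D$ (cf. \cite{Fr}). It has degree $6$, so $|\T^1|\simeq\PP^4$.

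\begin{prop}\label{prop:smooth}
For every reduced divisor $Q\in|\T^1|$ there is a flat projective family $t:\XX\to\DD$ over a disc, with fibers $X_t$ and $X_0=X$, such that:
\begin{itemize}
\item[(i)] in suitable local coordinates $(u,v,z,t)$, the total space is given by $uv=t$ at the points of $D\setminus Q$, and by $uv=tz$ at the points of $Q$;
\item[(ii)] for $t\neq0$, the surface $X_t$ is smooth and simply connected, with ample canonical class, $p_g=0$ and $K^2=2$.
\end{itemize}
\end{prop}

\begin{proof}
The sheaf $\T^0$ of derivations of $\O_X$ fits in an exact sequence
\[
0\longrightarrow T_{R_1}(-D)\oplus T_{R_2}(-D)\longrightarrow\T^0\longrightarrow T_D\longrightarrow0 .
\]
By Serre duality, $H^2(\T^0)$ is dual to the kernel of the sum of the restriction maps
\[
H^0(\Omega_{R_1}\otimes M)\oplus H^0(\Omega_{R_2}\otimes M)\longrightarrow H^0(2K_D).
\]
Since $\Omega_{R_i/E_i}\otimes M$ has degree $-1$ on the fibers, the $i$-th summand is the one-dimensional space $H^0(\pi_i^*\Omega_{E_i}\otimes M)$. Its image is spanned by $\xi_i\eta_i$. Hence $H^2(\T^0)=0$ by Lemma \ref{lemma:curve}(iii).

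We also have $H^1(\T^1)=0$, and $X$ is a local complete intersection. The local-to-global spectral sequence shows that $\Ext^2(\Omega_X,\O_X)=0$ and that $\Ext^1(\Omega_X,\O_X)\to H^0(\T^1)$ is surjective. So the Kuranishi space of $X$ is smooth, and it contains a disc whose tangent vector maps to a section of $\T^1$ with divisor $Q$. Along $D$, the corresponding family has local equations $uv=t\,g(z,t)$, where $g(z,0)$ is a local equation of $Q$. This gives (i). After shrinking the disc, the family is projective, and for $t\neq 0$ the fiber $X_t$ is smooth with ample canonical class, $K^2=2$ and $\chi(\O)=1$.

It remains to show that $X_t$ is simply connected, which gives $q=p_g=0$. Take the small resolution of $\XX$ that replaces $R_1$ by its blow-up $R_1'$ at $Q$. This is a semistable degeneration. So $X_t$ is obtained by removing tubular neighborhoods of $D$ from $R_1'$ and $R_2$, and gluing the two boundary circle bundles (cf. \cite{Pe}). The circle fiber bounds a disc in an exceptional curve of $R_1'$. By van Kampen's theorem, the fundamental group of $X_t$ is therefore the pushout of the fundamental groups of $E_1$ and $E_2$ over that of $D$.

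By Lemma \ref{lemma:curve}(i), both maps in this pushout are surjective, so the pushout is abelian. It thus equals the cokernel of $H_1(D,\ZZ)\to H_1(E_1,\ZZ)\oplus H_1(E_2,\ZZ)$, which is zero.
\end{proof}

\begin{defn}
Given $Q$, a fiber of $R_1$ or $R_2$ is {\it special} if it is tangent to $D$ or contains a point of $Q$. We denote by $\Sigma\subset X$ the union of the special fibers. The {\it ends} of a special fiber are its points on $D\setminus Q$.
\end{defn}

Let $I\subset D^6$ be the set of $6$-tuples of distinct points whose sum lies in $|\T^1|$. It is \'etale over $\PP^4$, hence smooth of pure dimension $4$.

\begin{lemma}\label{lemma:general}
Each component of $I$ dominates the product of any three factors of $D^6$. For general $Q$, each connected component of $\Sigma$ is of one of the following types:
\begin{itemize}
\item[(a)] a single fiber, tangent to $D$ and disjoint from $Q$;
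\item[(b)] the union of the two fibers through a point $q\in Q$. These are transversal to $D$, meet only at $q$, and contain no other point of $Q$.
\end{itemize}
In particular, each special fiber has exactly two ends.
\end{lemma}

\begin{proof}
Every line bundle of degree $3$ on $D$ has $h^0=2$. So all fibers of a projection $I\to D^3$ have dimension at most $1$, which proves the first assertion.

Thus any two points of a general $Q$ are general points of $D$. The fibers through a point of $Q$ therefore meet neither the tangent fibers nor the fibers through the other points of $Q$. The tangent fibers are pairwise disjoint in $X$ by Lemma \ref{lemma:curve}(ii). The two fibers through $q$ meet only at $q$ by Lemma \ref{lemma:curve}(i).
\end{proof}

\section{Entire curves on elliptic ruled surfaces}\label{sec:ruled}

The aim of this section is to determine the entire curves in $R_1$ and $R_2$ that meet $D$ only in $Q$. We write $R\to E=\CC/\Lambda$ for either of the two ruled surfaces, and assume that $Q$ is general in the sense of Lemma \ref{lemma:general}.

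We begin with algebraic curves.

\begin{prop}\label{prop:alg}
Let $Q\in|\T^1|$ be very general\footnote{That is, outside a suitable countable union of proper closed subvarieties.}. Let $E'\to E$ be any isogeny, and set $R'=R\times_EE'$ and $D'=D\times_EE'$. Then every section of $R'\to E'$ meets $D'$ at some point not lying over $Q$.
\end{prop}

\begin{proof}
There are countably many isogenies onto $E$, so we may fix one, with kernel $G$. By Lemma \ref{lemma:curve}(i), $D'$ is a connected \'etale $G$-cover of $D$. We identify $H^0(K_D)$ with the space of $G$-invariant forms on $D'$.

Let $P$ be the quotient of $\Pic(D')$ by the pullback of $\Pic^0(E')$. The image $\Xi\subset P$ of $\Pic(R')$ is countable. Let $I'\subset(D')^6$ be the preimage of $I$. Any six elements $\mu_j=\sum_g m_{j,g}\,g$ of $\ZZ[G]$ define a morphism
\[
a_\mu:I'\longrightarrow P,\qquad (q_1,\ldots,q_6)\longmapsto\sum_{j,g}m_{j,g}\,g(q_j).
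\]
On a component of $I'$ where $a_\mu$ is nonconstant, $a_\mu^{-1}(\Xi)$ is a countable union of proper subvarieties. We take $Q$ outside the images in $|\T^1|$ of all these subvarieties, for all $\mu$.

Suppose that a section $C'$ meets $D'$ only over $Q$. Then $C'|_{D'}=\sum m_{j,g}\,g(q_j)$ for some $\mu$ and some $(q_j)\in I'$ lying over $Q$. By our choice of $Q$, the map $a_\mu$ is constant on the component $I'_0$ of $I'$ through this point.

The cotangent space of $P$ consists of the forms $\theta\in H^0(K_{D'})$ with trace zero on $E'$. For such a form, set $\theta_j=\sum_g m_{j,g}\,g^*\theta$. Then $\sum_j\mathrm{pr}_j^*\theta_j$ vanishes on $I'_0$. By Abel's theorem, the conormal space of $I'_0$ consists of the covectors $\sum_j\mathrm{pr}_j^*\beta$ with $\beta\in H^0(K_D)$. Hence for every $(x_j)\in I'_0$ there is a $\beta\in H^0(K_D)$ with $\theta_j(x_j)=\beta(x_j)$ for all $j$. By Lemma \ref{lemma:general} we obtain
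\[
\det\big(\xi_1(x_j),\ \xi_2(x_j),\ \theta_j(x_j)\big)_{j=1,2,3}=0
\quad\mbox{for all }(x_1,x_2,x_3)\in(D')^3 .
\]
Fix general $x_2,x_3$. The identity says that $\theta_1$ is the unique element of $H^0(K_D)$ with values $\theta_2(x_2)$ at $x_2$ and $\theta_3(x_3)$ at $x_3$. In particular $\theta_1(x_2)=\theta_2(x_2)$ for general $x_2$. The same applies to any three indices, so
\begin{equation}\label{eq:theta}
\theta_1=\cdots=\theta_6\in H^0(K_D).
\end{equation}

For each nontrivial character $\chi$ of $G$, Riemann--Roch provides a nonzero $\theta$ with $g^*\theta=\chi(g)\theta$ for all $g$. Its trace is zero, since $G$ acts trivially on $H^0(K_{E'})$. By \eqref{eq:theta} we get $\sum_gm_{j,g}\chi(g)=0$. Hence $m_{j,g}$ does not depend on $g$. Applying \eqref{eq:theta} to a nonzero form of trace zero on $D$, we see that it does not depend on $j$ either. Thus $C'|_{D'}$ is the pullback of $mQ$ for some integer $m$.

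Suppose that $g(C')\neq C'$ for some $g\in G$. These two sections are numerically equivalent, and both have contact of order $m$ with $D'$ at every point over $Q$. Writing $M'$ for the pullback of $M$, we find by \eqref{eq:num} and adjunction that
\[
(C')^2=C'\cdot g(C')\geq C'\cdot D'=M'\cdot C'-K_{R'}\cdot C'=M'\cdot C'+(C')^2 .
\]
This is impossible, as $M'$ is ample. So $C'$ is the pullback of a section $C$ of $R$, with $C\cdot D=6m$. But $C\equiv M+bF$ for some integer $b$, and \eqref{eq:num} gives $C\cdot D=2+3b$. This is a contradiction modulo $3$.
\end{proof}

\begin{defn}
An {\it admissible section} over an open set $\Omega\subset\CC$ is a holomorphic map $s:\Omega\to R$ such that $\pi(s(z))=z\bmod\Lambda$ and $s(\Omega)\cap D\subset Q$. We denote by $\Sec$ the space of admissible sections over $\CC$, with the topology of locally uniform convergence.
\end{defn}

The lattice $\Lambda$ acts on $\Sec$ by translation. Let $N\subset\CC$ be the closed discrete set of points over which the fiber of $R$ is special.

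\begin{lemma}\label{lemma:compact}
Let $s_n$ be admissible sections over discs $\{|z|<r_n\}$, with $r_n\to\infty$. Then a subsequence converges locally uniformly to an element of $\Sec$. In particular, $\Sec$ is compact.
\end{lemma}

\begin{proof}
Locally over $\CC\setminus N$, we can trivialize $R$ so that $D$ becomes $\{0,1,\infty\}$. By Montel's theorem, a subsequence converges on $\CC\setminus N$ to a section $s$. By Hurwitz's theorem, $s$ either avoids $D$ or is contained in $D$. In the second case $s$ extends to a nonconstant holomorphic map $\CC\to D$, because $D\to E$ is finite. As $D$ has genus two, $s$ must avoid $D$.

The fiber over a point $b\in N$ has an end at which $D$ is transversal to it. Trivialize $R$ near $b$ so that the corresponding branch of $D$ is at infinity. The $s_n$ become holomorphic functions on a fixed disc around $b$. They converge uniformly on a small circle around $b$, hence also inside it. So the subsequence converges on $\CC$, and the limit is admissible by Hurwitz's theorem.
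\end{proof}

\begin{prop}\label{prop:finite}
The set $\Sec$ is finite.
\end{prop}

\begin{proof}
For $s\in\Sec$ and $b\in N$, let $m_b(s)$ be the multiplicity of $s^*D$ at $b$. All the divisors $s^*D$ are supported on $N$, so each $m_b$ is locally constant on $\Sec$ by the argument principle. Since $\Sec$ is compact, it suffices to find a radius $r$ such that $s$ is determined by the numbers $m_b(s)$ with $|b|<r$.

The diagonal $\Delta\subset R\times_ER$ satisfies
\[
\O(2\Delta)\simeq\O(-K_R)\boxtimes\O(-K_R)\simeq\O(D-M)\boxtimes\O(D-M).
\]
Choose a smooth metric on $\O(D)$, and a metric on $M$ with positive curvature $\omega$. Give $\O(2\Delta)$ the induced metric. Let $\sigma_D$ and $\sigma_{2\Delta}$ be sections defining $D$ and $2\Delta$, with $\|\sigma_{2\Delta}\|\leq1$. For distinct $s,\tilde s\in\Sec$, define functions on $\CC$ by
\[
u=\log\|\sigma_{2\Delta}(s,\tilde s)\|\leq0,\qquad
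w=\log\|\sigma_D(s)\|+\log\|\sigma_D(\tilde s)\| .
\]
We normalize $dd^c$ so that $dd^c\log|z|$ is the Dirac mass at $0$. We claim that there are constants $c,C>0$, independent of $s$ and $\tilde s$, with the following properties:
\begin{itemize}
\item[(1)] $u+C|z|^2$ is subharmonic, and $w$ has $L^1$-norm at most $C$ on every disc of radius $1$;
\item[(2)] $dd^c(u-w)\geq c\,dd^c|z|^2$ on every open set where $s^*D=\tilde s^*D$;
\item[(3)] if $m_b(s)\neq m_b(\tilde s)$, then $u(z)\geq-C$ for some $z$ with $|z-b|\leq1$.
\end{itemize}

Since $\Sec$ is compact and $\Lambda$-invariant, the derivatives of its elements are uniformly bounded on $\CC$. For the same reason, and because no element is contained in $D$, the functions $\log\|\sigma_D(s)\|$ are uniformly bounded in $L^1$ on discs of radius $1$. Together with the Poincar\'e--Lelong formula, this gives (1).

The same formula yields
\[
dd^c(u-w)=2(s,\tilde s)^*\Delta-s^*D-\tilde s^*D+s^*\omega+\tilde s^*\omega .
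\]
Each fiber contains at most one point of $Q$, and $D$ is a local section there. So if $m_b(s)=m_b(\tilde s)=m$, then $s$ and $\tilde s$ have contact of order at least $m$ at $b$. As $\omega$ dominates a positive multiple of the pullback of the flat form on $E$, we get (2).

If (3) failed for every $C$, we could translate by $\Lambda$ and extract sequences $s_n,\tilde s_n$ with a common limit and with $m_b(s_n)\neq m_b(\tilde s_n)$ for a fixed $b$. This is impossible, since $m_b$ is locally constant. The claim is proved.

Suppose now that no radius $r$ as above exists. Then there are pairs $s_n\neq\tilde s_n$, with associated functions $u_n,w_n$, radii $r_n\to\infty$ and points $z_n$ such that
\[
s_n^*D=\tilde s_n^*D\ \mbox{ on }\{|z|<r_n\},\qquad |z_n|\leq r_n+1,\qquad u_n(z_n)\geq-r_n .
\]
Indeed, if the two divisors differ, we take $r_n$ maximal and apply (3). If they agree everywhere, we take any $z_n$ at which $u_n$ is finite, and then take $r_n$ large.

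Set $U_n(z)=r_n^{-2}u_n(r_nz)$. We may assume that $z_n/r_n\to\zeta$, with $|\zeta|\leq1$. We have $U_n\leq0$ and $U_n(z_n/r_n)\to0$, and $U_n+C|z|^2$ is subharmonic. By the compactness theorem for subharmonic functions and Hartogs' lemma \cite[Thms. 3.2.12 and 3.2.13]{Ho}, a subsequence converges in $L^1_{\rm loc}$ to a function $U\leq0$ such that $U+C|z|^2$ is subharmonic and $U(\zeta)=0$. In particular, the mean of $U$ over the disc of radius $\varepsilon$ around $\zeta$ is at least $-C\varepsilon^2$.

By (1), the functions $r_n^{-2}w_n(r_nz)$ tend to $0$ in $L^1_{\rm loc}$. So (2) shows that $U-c|z|^2$ is subharmonic on the unit disc. The maximum principle then gives
\[
U(z)\leq-c\,\max\{1-|z|^2,0\}\qquad\mbox{for all }z\in\CC .
\]
As $|\zeta|\leq1$, the same mean is at most $-c'\varepsilon$ for some $c'>0$ and all small $\varepsilon$. This is a contradiction.
\end{proof}

From now on we assume that $Q$ is very general, so that Proposition \ref{prop:alg} holds for both $R_1$ and $R_2$.

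\begin{corollary}\label{cor:ruled}
Every entire curve $g:\CC\to R$ with $g(\CC)\cap D\subset Q$ is contained in a special fiber.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:finite}, any element of $\Sec$ is invariant under a sublattice $\Lambda'\subset\Lambda$ of finite index. It descends to a section over $E'=\CC/\Lambda'$, which Proposition \ref{prop:alg} forbids. Thus $\Sec$ is empty.

Lift $\pi\circ g$ to an entire function $h$. If $h$ is nonconstant, then by Bloch's theorem it has inverse branches on arbitrarily large discs. The maps $g\circ h^{-1}$ are admissible sections over these discs. After translating them by $\Lambda$, Lemma \ref{lemma:compact} produces an element of $\Sec$, a contradiction.

So $g$ lies in a fiber. By Picard's theorem this fiber has at most two points on $D\setminus Q$, hence it is special.
\end{proof}

\section{Entire curves on the smoothings}\label{sec:hyp}

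This section contains the proofs of Theorems \ref{main1} and \ref{main2}.

Let $\XX\subset\PP^n\times\DD$ be a family as in Proposition \ref{prop:smooth}, for a very general $Q$. Let $\kappa$ be the standard K\"ahler form of $\PP^n\times\DD$, and let $\DD_1$ be the unit disc. Throughout, $(t_k)$ denotes a sequence of nonzero parameters tending to $0$.

We use the rescaling lemma of Brody and Zalcman \cite{Br,Zal} in the following form. If a sequence of holomorphic maps $f_k:\DD_1\to X_{t_k}$ is not normal at $z_0$, then along a subsequence there are $z_k\to z_0$ and $r_k\to0$ such that $f_k(z_k+r_kz)$ converges locally uniformly to an entire curve in $X$.

\begin{lemma}\label{lemma:limit}
Let $g:\CC\to X$ be an entire curve that is a locally uniform limit of holomorphic maps $g_k$ from discs exhausting $\CC$ to $X_{t_k}$. Then $g(\CC)\subset\Sigma$.
\end{lemma}

\begin{proof}
The curve lies in one component, say $R_1$, and it is not contained in $D$. Suppose that $g(z_0)\in D\setminus Q$. Near this point $\XX$ is given by $uv=t$, with $R_1=\{v=0\}$. The functions $u\circ g_k$ have no zeros near $z_0$, whereas their limit has an isolated zero at $z_0$. This contradicts Hurwitz's theorem. So Corollary \ref{cor:ruled} applies.
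\end{proof}

Let $Z$ be a connected component of $\Sigma$. If $x$ is an end of a fiber of $R_i$ contained in $Z$, let $B_x$ be a small neighborhood of $x$ in the other surface $R_{3-i}$. By Lemma \ref{lemma:general}, the germ of $X$ along $Z$ consists of the germs of the ruled surfaces along the fibers in $Z$, together with the $B_x$. In a small neighborhood of $Z$ in $\XX$, the $B_x$ are pairwise disjoint Cartier divisors, and $B_x\cap Z=\{x\}$.

We call a sum $B$ of distinct divisors $B_x$ {\it full} if it contains at least one end of each fiber in $Z$. Since each fiber has two ends, the sum of all the $B_x$ remains full when any one of them is omitted.

\begin{lemma}\label{lemma:nbhd}
There is a relatively compact open neighborhood $W_Z$ of $Z$ in $\XX$, with $\overline W_Z\cap\Sigma=Z$, such that the following objects exist near $\overline W_Z$:
\begin{itemize}
\item[(i)] holomorphic functions $h_1,\ldots,h_l$ on $X$ whose common zero set is $Z$;
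\item[(ii)] for each full $B$, a smooth function $\varphi_B\geq0$ on $\XX\setminus B$, tending to $+\infty$ along $B$, such that for some $c,C>0$
\[
dd^c\varphi_B\geq c\,\kappa\qquad\mbox{and}\qquad\varphi_B\leq\log(1/|t|)+C.
\]
\end{itemize}
In particular, $W_Z\cap X_t$ contains no entire curve for $t\neq0$.
\end{lemma}

\begin{proof}
(i) For each fiber in $Z$, pull back to its ruled surface a local coordinate on the base that vanishes at the image of the fiber. If $Z$ is of type (b), then $\pi_1|_D$ and $\pi_2|_D$ are local isomorphisms at $q$, so we can choose the two coordinates to agree on $D$ near $q$. At each end $x$, restrict the function to $D$ and extend it arbitrarily to $B_x$. This gives one holomorphic function on $X$ near $Z$. For each end $x$, take in addition the function that is a local equation of $D$ on $B_x$ and is zero on the other components. The common zero set of these functions is $Z$.

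(ii) The line bundle $\O(B)$ has positive degree on each component of $Z$. So its restriction to $Z$ has a metric whose curvature is positive on the Zariski tangent spaces of $Z$. Extend this metric to a neighborhood of $Z$ and multiply it by $e^{-A\psi}$. Here $\psi$ is obtained by patching, with a partition of unity, sums of squared moduli of local generators of the ideal of $Z$. Along $Z$, the Levi form of $\psi$ is semipositive, with kernel the Zariski tangent space of $Z$. For large $A$, the new metric therefore has positive curvature near $Z$.

Let $\sigma_B$ be a section defining $B$, scaled to have norm at most $1$, and set $\varphi_B=-\log\|\sigma_B\|$. The first inequality holds on a small enough $W_Z$. The second holds because $t$ vanishes on $B$, so that $|t|/\|\sigma_B\|$ is bounded.

For the last assertion, note that $\varphi_B$ is bounded and strictly plurisubharmonic on $W_Z\cap X_t$.
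\end{proof}

\begin{prop}\label{prop:dich}
Let $f_k:\DD_1\to W_Z\cap X_{t_k}$ be holomorphic maps. After passing to a subsequence, either $f_k$ converges locally uniformly, or the distance from $f_k(z)$ to $Z$ tends to $0$ locally uniformly in $z$.
\end{prop}

\begin{proof}
Let $h$ be one of the functions of Lemma \ref{lemma:nbhd}(i). Extend it locally to holomorphic functions on $\XX$, and patch these with a partition of unity to a smooth function $\tilde h$ near $\overline W_Z$. Two local extensions differ by a multiple of $t$. Hence both $\tilde h$ and $\tilde h^2$ are locally the sum of a holomorphic function and $t$ times a smooth function.

Let $G$ be the real or imaginary part of $\tilde h$ or $\tilde h^2$, and fix a full $B$. On $W_Z\cap X_t$ we have $\pm dd^cG\geq-C_1|t|\kappa$ for some constant $C_1$. So for a suitable constant $C_2$, both functions $\pm G+C_2|t|\varphi_B$ are plurisubharmonic there. By Lemma \ref{lemma:nbhd}(ii), $|t|\varphi_B$ tends to $0$ uniformly as $t\to0$. By the maximum principle, on any smaller disc, $G\circ f_k$ differs by $o(1)$ from the Poisson integral of its boundary values.

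After passing to a subsequence, each $\tilde h_j\circ f_k$ thus converges locally uniformly to a function $H_j$ such that $H_j$ and $H_j^2$ are harmonic. This gives $\partial_zH_j\cdot\partial_{\overline z}H_j=0$, so $H_j$ is holomorphic or antiholomorphic. If all the $H_j$ vanish identically, the second alternative holds. We may therefore assume that their common zero set $A$ is discrete, and we show that $(f_k)$ is normal.

Suppose that $(f_k)$ is not normal at a point $z_0\notin A$. Rescaling gives an entire curve in $\overline W_Z\cap X$ on which each $h_j$ has the constant value $H_j(z_0)$. This curve is disjoint from $Z$, contradicting Lemma \ref{lemma:limit}. So we may assume that $f_k$ converges on $\DD_1\setminus A$ to a holomorphic map $f$.

The image of $f$ is contained in at most one of the divisors $B_x$. Let $B$ now be the sum of those $B_x$ that do not contain it. Then $B$ is full and $f^{-1}(B)$ is countable. Given $z_0\in A$, choose a small circle around $z_0$ that avoids $A\cup f^{-1}(B)$. The subharmonic functions $\varphi_B\circ f_k$ are uniformly bounded on this circle, hence inside it. If $(f_k)$ were not normal at $z_0$, rescaling would give an entire curve on which $\varphi_B$ is bounded. This is impossible, as $\varphi_B$ is strictly plurisubharmonic.
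\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Proposition \ref{prop:smooth} and Brody's theorem, it suffices to show that $X_t$ contains no entire curve for small $t\neq0$. Suppose instead that there are entire curves $f_k:\CC\to X_{t_k}$.

Cover $X$ by a finite family $\mathcal W$ of open subsets of $\XX$, consisting of all the $W_Z$ and of sets that are relatively compact in affine charts of $\PP^n\times\DD$. For large $k$ these sets cover $X_{t_k}$. Define
\[
\rho_k(z)=\sup\big\{r \;\big|\; f_k(\{|\zeta-z|<r\})\mbox{ is contained in a member of }\mathcal W\big\}.
\]
No member of $\mathcal W$ contains $f_k(\CC)$, by Lemma \ref{lemma:nbhd} and Liouville's theorem. So $\rho_k$ is finite, positive and $1$-Lipschitz.

There is a point $z_k$ such that $\rho_k\geq\rho_k(z_k)/2$ on the disc of radius $k\rho_k(z_k)$ around $z_k$. Otherwise, by repeatedly moving to a point violating this inequality, we would obtain a convergent sequence along which $\rho_k$ tends to $0$. Set
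\[
g_k(z)=f_k\big(z_k+\rho_k(z_k)z\big).
\]
Then $g_k$ maps each disc of radius $1/3$ centered in $\{|z|<k\}$ into a member of $\mathcal W$. On the other hand,
\begin{equation}\label{eq:big}
g_k(\{|z|\leq2\})\ \mbox{ is contained in no member of }\mathcal W .
\end{equation}

Cover $\CC$ by countably many open discs of radius $1/3$. By Proposition \ref{prop:dich}, Montel's theorem and a diagonal argument, we may assume that on each of them $g_k$ either converges or tends to a component of $\Sigma$, locally uniformly. If $g_k$ tends to a component $Z$ on one disc, it does so on every overlapping disc. Indeed, the components of $\Sigma$ are disjoint, and a holomorphic limit that maps a nonempty open set into $Z$ maps the whole disc into $Z$. This leaves two cases.

If $g_k$ tends to some $Z$ locally uniformly on $\CC$, then $g_k(\{|z|\leq2\})\subset W_Z$ for large $k$. This contradicts \eqref{eq:big}.

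Otherwise $g_k$ converges locally uniformly on $\CC$ to a holomorphic map whose image is not contained in $\Sigma$. This map is constant by Lemma \ref{lemma:limit}, which again contradicts \eqref{eq:big}.
\end{proof}

\begin{remark}
Hyperbolicity is open in smooth proper families for the classical topology \cite{Br}. So the surfaces of Theorem \ref{main1} form a nonempty open subset of the moduli space of surfaces of general type with $p_g=0$ and $K^2=2$. As algebraic points are dense in that space, some of these surfaces are defined over number fields.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main2}]
Noether's formula gives $c_2(S)=10$. So the intersection form of $S$ is unimodular of signature $(1,7)$. It is therefore odd, and isomorphic to that of $Y$. Both surfaces are simply connected, so they are homeomorphic by \cite{Fre} and $h$-cobordant by \cite{Wa}.

We conclude as Catanese and LeBrun do for the Barlow surface in \cite{CL}. By the $h$-cobordism theorem, $S\times N$ is diffeomorphic to $Y\times N$ for every closed simply connected manifold $N$ of positive dimension. Replacing the factors of $S^k$ one at a time gives a diffeomorphism with $Y^k$ for $k\geq2$.
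\end{proof}

\end{document}
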